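\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Cdim}{Cdim}

\title{Conformal dimension of non-simple SLE: from one to two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

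\begin{abstract}
In this article we study the conformal dimension of the $\mathrm{SLE}_\kappa$ trace for $\kappa\in(4,8)$. We prove that it is almost surely equal to $1$ whenever the adjacency graph of the complementary components is connected, which includes $4<\kappa\le 5.61$. We also prove that it tends to $2$ as $\kappa\uparrow 8$. Thus the conjectured value $1+\kappa/8$ fails near $4$ and is asymptotically correct at $8$. The remaining values of $\kappa$ are left open.
\end{abstract}

\tableofcontents

\part{Introduction}

\section{Introduction}

For $\kappa<8$ the trace of $\mathrm{SLE}_\kappa$ has Hausdorff dimension $1+\kappa/8$ \cite{RS,Bef}. One can ask how much of this roughness survives a change of metric that distorts relative distances in a controlled way. The \emph{conformal dimension} $\Cdim X$ of a metric space, introduced by Pansu \cite{Pan}, is the infimum of the Hausdorff dimensions of its quasisymmetric images; see \cite{MT}. For a nondegenerate curve it lies between $1$ and the Hausdorff dimension. Binder, Hakobyan and Li asked for the conformal dimension of SLE, and conjectured the value $1+\kappa/8$ for $0<\kappa<8$ \cite[Conjecture 9.3]{BHL}.

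Several other random spaces have been treated. The Brownian graph has conformal dimension $3/2$, equal to its Hausdorff dimension \cite{BHL}, while the dimension of fractal percolation can be lowered \cite{RoSu}. Miller and Tian obtained the values $1$ for the Brownian tree and $2$ for the Brownian sphere \cite{MTtree,MTsphere}. Questions on loop ensembles are raised in \cite{CLM}.

Here we take $\kappa\in(4,8)$ and let $\eta$ be chordal $\mathrm{SLE}_\kappa$ in $\HH$ from $0$ to $\infty$. The components of $\HH\setminus\eta$ are called \emph{bubbles}, and two bubbles are adjacent if their boundaries meet. Let $\K$ be the set of $\kappa\in(4,8)$ for which the resulting graph is almost surely connected. Gwynne and Pfeffer \cite{GP} proved that $(4,\kappa_0)\subset\K$, where $\kappa_0\approx5.6158$. Kavvadias, Miller and Schoug \cite{KMS} proved that the trace is conformally removable for $\kappa\in\K$. At the other end, Liu and Zhuang \cite{LZ} found a topological Sierpi\'nski carpet in the trace for $\kappa$ near $8$. These are the works closest to ours. We know of no earlier computation of the conformal dimension of a non-simple, non-space-filling SLE, and of no lower bound above $1$.

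\paragraph{Weights and good scales}
For the upper bound we build a metric from weights on balls, in the tradition of \cite{KL,Car13,MTtree}. Suppose that finitely many points cut the trace in an annulus. The cost of passing one of them can be shared among $j$ concentric circles, with weight $1/j$ each. The $p$-th powers of the weights then sum to order $j^{1-p}$, which is small for any $p>1$. Local cut points are used to this effect by Carrasco Piaggio \cite{Car14}.

Two difficulties arise for SLE. First, the gain $j^{1-p}$ takes $j$ dyadic scales, so a small positive density of bad scales could cancel it. We therefore need a hereditary notion of good ball. Second, the trace in a ball is not determined by the underlying Gaussian free field near that ball. We show that, up to a few small pieces, it belongs to a finite list that is so determined.

For the lower bound we put a well spread random continuum inside the trace and apply Pansu's length--area argument. Comparing SLE near $\kappa=8$ with fractal percolation through local events of the field is the idea of \cite{LZ}. The hereditary recursion, which we use in both bounds, goes back to Chayes, Chayes and Durrett \cite{CCD}.

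\section{Main results and Overview}

\begin{theorem}\label{thm:one}
Let $\kappa\in\K$; for example, let $4<\kappa\le5.61$. Then almost surely $\Cdim\eta[0,t]=1$ for every $t>0$.
\end{theorem}

\begin{theorem}\label{thm:two}
For every $q<2$ there is $\kappa_q<8$ such that, for each $\kappa\in(\kappa_q,8)$, almost surely $\Cdim\eta[0,t]\ge q$ for every $t>0$.
\end{theorem}

\begin{remark}
The proof of Theorem \ref{thm:one} uses $\kappa\in\K$ only through the following almost sure property, supplied by \cite{KMS}.
\begin{enumerate}
\item[(R)] Each point of $\eta\cap\HH$ has arbitrarily small open neighbourhoods whose boundaries meet $\eta$ in finite sets.
\end{enumerate}
No bound on the sizes of these finite sets is needed.
\end{remark}

\subsection{Overview}
\begin{itemize}
\item In Part \ref{part:metric} we construct the metric and reduce Theorem \ref{thm:one} to a summability estimate.
\item In Part \ref{part:balls} we prove that estimate.
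\item In Part \ref{part:lower} we reduce Theorem \ref{thm:two} to the existence of a family of good squares.
\item In Part \ref{part:squares} we estimate the bubbles for $\kappa$ near $8$ and obtain that family.
\item In Part \ref{part:app} we list some questions, state the known results on SLE that we use, and prove two Gaussian estimates.
\end{itemize}

\section{Notations}

A homeomorphism $f:(X,d)\to(Y,d')$ is \emph{quasisymmetric} if there is a homeomorphism $\omega$ of $[0,\infty)$ such that, for distinct $x,y,y'$,
\[
\frac{d'(f(x),f(y))}{d'(f(x),f(y'))}\le\omega\Big(\frac{d(x,y)}{d(x,y')}\Big).
\]
Inverses and restrictions of such maps are quasisymmetric. In particular $\Cdim$ is monotone under inclusion. Balls are open, and $cB$ is the ball concentric with $B$ and $c$ times as large. We use the same notation for squares. The letter $\eta$ also denotes the whole trace.

\subsection{The field and the space-filling curve}
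We realize $\eta$ as the counterflow line of a Gaussian free field $h$ on $\HH$ with bounded, piecewise constant boundary values. Let $S$ be the associated space-filling $\mathrm{SLE}_\kappa$, parametrized by area \cite{MS}. It fills each bubble $V$ during a time interval $[a_V,b_V]$. The properties (S1)--(S4) that we need are listed in Appendix \ref{app:sle}.

Put $\chi=\sqrt\kappa/2-2/\sqrt\kappa\in(0,1)$. For a ball $U$, let $\F(U)$ be the completed $\sigma$-algebra of $h|_U$ modulo additive multiples of $2\pi\chi$. By Lemma \ref{lem:dec} there are absolute constants $C_0,\lambda\ge1$ such that
\begin{equation}\label{eq:dec}
\PP\Big[\bigcap_{i}A_i\Big]\le\prod_i C_0\,\PP[A_i]^{1/\lambda}
\end{equation}
whenever $A_i\in\F(U_i)$ and the balls $2U_i\subset\HH$ are disjoint.

\subsection{Rings and cuts}
A \emph{grid ball} is a ball $B(z,r)$ with $r\in2^{\Z}$ and $z\in r\Z^2$. A grid ball $B$ is \emph{inner} if $24B\subset\HH$.

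Let $\rho\in2^\Z$ and $s\ge2\rho$. The \emph{ring} with centre $y$, radius $s$ and mesh $\rho$ is the set of grid balls of radius $\rho$ that meet the circle $\partial B(y,s)$. It has at most $30s/\rho$ elements, and they cover the closed $\rho/4$-neighbourhood of the circle. The \emph{collar} of the ring is the $25\rho$-neighbourhood of the circle. It contains $24B'$ for each ball $B'$ of the ring.

Put $j_0=\lceil4\lambda\rceil$.

\begin{definition}\label{def:cut}
Let $B=B(z,r)$ be a grid ball and $j\ge j_0$. A \emph{cut disc of order $j$} is a closed disc
\[
\overline B(y,2^{-j-1}r),\qquad y\in(z+2^{-j-3}r\Z^2)\cap(5B\setminus2B).
\]
Its \emph{rings} are those with centre $y$, radius $2^{-i}r$ and mesh $2^{-i-7}r$, for $1\le i\le j$.

Let $k\ge j_0$. A \emph{$k$-cut} of a set $F$ at $B$ is a finite family of cut discs of orders at most $k$ with the following property. No finite sequence of points of $F$ outside these discs, with steps shorter than $2^{-k}r$, starts in $3B$ and ends outside $4B$. The \emph{cost} of the cut is $\sum j^{1-p}$, summed over the orders of its discs.
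\end{definition}

The rings of one cut disc have at most $3840$ balls each. Their collars are disjoint, lie in $6B\setminus B$, and miss the disc. A $k$-cut of $F$ is also a $k'$-cut of any subset of $F$, for any $k'\ge k$. The definition involves only the part of $F$ in
\[
A_B=\{x:\tfrac52r\le|x-z|\le\tfrac92r\}.
\]
A set of diameter at most $2^{-j-3}r$ that meets $A_B$ lies in the interior of some cut disc of order $j$.

\subsection{Choices for parameters}
For Theorem \ref{thm:one} we fix $\kappa\in\K$, $p\in(1,2)$ and $\varepsilon_0=10^{-5}$. We then choose, in this order:
\begin{enumerate}
\item a large power of two $J$, in \eqref{eq:bdry};
\item a small probability $\delta$, in Section \ref{sec:rec};
\item a large integer $k$, by Proposition \ref{prop:local};
\item a small weight $\tau\le1/2$, in \eqref{eq:bdry} and \eqref{eq:tau}.
\end{enumerate}
We put $\beta=2^{-k-10}/J$. For Theorem \ref{thm:two} we first choose a large integer $M$, then a small probability $\delta$, and finally $\kappa$ close to $8$.

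\part{Quasisymmetric metric for connected bubbles}\label{part:metric}

\section{Definition of the weighted tree}

This section is deterministic. Fix a compact set $E$ with more than one point, and a grid ball $B_0\supset E$ of radius $r_0\ge\diam E$.

\subsection{The two rules}
Each grid ball $B=B(z,r)$ is assigned one of two rules. A rule specifies a \emph{reach} $R_B$ and weighted \emph{heavy children}.
\begin{itemize}
\item \emph{Plain rule.} Here $R_B=22r$. Take the $J$ rings with centre $z$, radii $(20+i/J)r$ for $1\le i\le J$, and mesh $r/(64J)$. Their balls are the heavy children, with weight $1/J$.
\item \emph{Cut rule.} Here $R_B=6r$. Take a $k$-cut of $E$ at $B$. For each of its discs, of order $j$ say, select $\lceil j/2\rceil$ of the $j$ rings. Their balls are heavy children, with weight $1/\lceil j/2\rceil$.
\end{itemize}
Under either rule, the \emph{light children} are the grid balls of radius $r/32$ that meet $B(z,R_B+r)$. They have weight $\tau$, and their number is at most an absolute constant $N_L$. A ball that occurs as a child in several ways is counted once for each. We write $t(B,B')$ for the weight of a child. All weights are at most $1/2$, and all children have radii in $[\beta r,r/32]$.

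Let $\Omega(B)=B(z,R_B+2r)$, which is $24B$ or $8B$. Then
\begin{equation}\label{eq:nest}
24B'\subset B(z,R_B)\ \text{ for heavy }B',\qquad 24B'\subset\Omega(B)\ \text{ for all children }B'.
\end{equation}
In particular $\Omega(B')\subset\Omega(B)$, and children of inner balls are inner. Moreover,
\begin{equation}\label{eq:away}
24B'\cap16B=\emptyset\quad\text{for heavy children under the plain rule.}
\end{equation}

A \emph{node} $\nu$ is a finite path from $B_0$ in which each ball is a child of the previous one and all balls meet $E$. Its weight $w(\nu)$ is the product of the weights along the path. Its last ball is $B_\nu$, with radius $r_\nu$.

\begin{proposition}\label{prop:tree}
If $\sum_\nu w(\nu)^p<\infty$, then $\Cdim E\le p$.
\end{proposition}

\subsection{Bump functions}
For the rest of this section we discard all balls that miss $E$.

\begin{lemma}\label{lem:bump}
There are functions $u_B:E\to[0,1]$, one for each $B=B(z,r)$, such that
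\begin{equation}\label{eq:supp}
u_B=1\text{ on }E\cap B,\qquad u_B=0\text{ on }E\setminus B(z,R_B),
\end{equation}
and, whenever $|x-x'|\le\beta r$,
\begin{equation}\label{eq:lip}
|u_B(x)-u_B(x')|\le\max_{B'\text{ child of }B}t(B,B')\,|u_{B'}(x)-u_{B'}(x')|.
\end{equation}
\end{lemma}

\begin{proof}
Given a family $(u_B)$ satisfying \eqref{eq:supp}, we define a new family $(\tilde u_B)$. Let $x,x'\in E$ with $|x-x'|\le\beta r$.

\paragraph{Rings}
For a ring of heavy children, with centre $y$ and radius $s$, put
\[
v=\max\Big(\one_{\{|\cdot-y|\ge s\}},\ \max_{B'\text{ in the ring}}u_{B'}\Big).
\]
If the indicator differs at $x$ and $x'$, then both points lie in balls of the ring, and $v(x)=v(x')=1$. So in all cases
\[
|v(x)-v(x')|\le\max_{B'}|u_{B'}(x)-u_{B'}(x')|.
\]
Also $v(x)=v(x')$ unless one of the two points lies in the collar.

Let $\psi$ be the average of the functions $v$, either over the $J$ rings of the plain rule or over the selected rings of one cut disc. The collars involved are more than $\beta r$ apart, so at most one term differs at $x$ and $x'$. Hence $|\psi(x)-\psi(x')|$ is bounded by the right side of \eqref{eq:lip}.

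\paragraph{The new functions}
Under the plain rule put $\tilde u_B=1-\psi$.

Under the cut rule, let $X$ be the set of points that can be reached from $3B$ by a sequence in $E$ as in Definition \ref{def:cut}. Then $E\cap B\subset X\subset4B$. Put $\tilde u_B=\one_X\min\psi$, where the minimum is over the discs of the cut and equals $1$ if there are none. Each $\psi$ equals $1$ on $E\cap B$ and $0$ on its own disc. If $x\in X$ and $x'\notin X$, then $x'$ lies in a disc of the cut. For that disc,
\[
\tilde u_B(x)-\tilde u_B(x')\le\psi(x)=\psi(x)-\psi(x').
\]
Thus under both rules $\tilde u_B$ satisfies \eqref{eq:supp}, and \eqref{eq:lip} holds with $\tilde u_B$ on the left.

\paragraph{Limit}
Iterate this operation, starting from $u_B=\one_B$. Take pointwise limits along a fixed non-principal ultrafilter. Each ball has finitely many children, so both properties pass to the limit.
\end{proof}

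\subsection{Proof of Proposition \ref{prop:tree}}
For $x,y\in E$ and $0<s\le r_0$, define
\[
D(x,y)=\sup_\nu w(\nu)|u_{B_\nu}(x)-u_{B_\nu}(y)|,\qquad
m(x,s)=\sup\{w(\nu):x\in B_\nu,\ r_\nu\le s\}.
\]
Constants in this proof depend only on $\beta$ and $\tau$. Passing to a light child that contains $x$ shows that $m>0$ and
\begin{equation}\label{eq:doub}
m(x,s/2)\ge\tau\,m(x,s).
\end{equation}

\paragraph{Nearby nodes}
Let $\alpha=\log2/\log(1/\beta)$. We claim that
\begin{equation}\label{eq:near}
w(\nu)\le C(r_\nu/s)^\alpha\,m(x,s)\qquad\text{if }r_\nu\le s\text{ and }\dist(x,\Omega(B_\nu))\le s.
\end{equation}
Let $\nu'$ be the last node on the path to $\nu$ with $r_{\nu'}\ge s$. Then $r_{\nu'}\le s/\beta$. Each step at least halves the weight and multiplies the radius by at least $\beta$. Therefore $w(\nu)\le(r_\nu/s)^\alpha w(\nu')$.

Let $\mu$ be the node from which the path to $\nu'$ takes its last heavy step, or the root if there is no such step. Let $\ell$ be the number of light steps between $\mu$ and $\nu'$. Then
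\[
w(\nu')\le\tau^\ell w(\mu),\qquad r_\mu\le\beta^{-2}32^\ell s.
\]
The point $x$ lies in a light child of $B_\mu$. This follows from \eqref{eq:nest} and $s<r_\mu$ if there is a heavy step, and from $E\subset B_0$ otherwise. Descend from $\mu$ through light children containing $x$. After at most $\ell+C$ steps the radius is at most $s$. Hence $m(x,s)\ge\tau^{\ell+C}w(\mu)\ge\tau^Cw(\nu')$, which proves \eqref{eq:near}.

\paragraph{Quasisymmetry}
Let $s=|x-y|>0$. By repeated use of \eqref{eq:lip}, the supremum defining $D(x,y)$ may be restricted to nodes with $r_\nu\le\min(s/\beta,r_0)$. A node contributes only if $\Omega(B_\nu)$ contains $x$ or $y$. So \eqref{eq:near} and \eqref{eq:doub} give $D(x,y)\le Cm(x,s)$.

Conversely, if $x\in B_\nu$ and $r_\nu\le s/23$, then $u_{B_\nu}(x)=1$ and $u_{B_\nu}(y)=0$. With \eqref{eq:doub} we obtain
\begin{equation}\label{eq:comp}
C^{-1}m(x,|x-y|)\le D(x,y)\le C\,m(x,|x-y|).
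\end{equation}
Thus $D$, a bounded supremum of pseudometrics, is a metric. The ratio $m(x,ts)/m(x,s)$ is at most $Ct^\alpha$ for $t\le1$, by \eqref{eq:near}. It is at most $Ct^{\log_2(1/\tau)}$ for $t\ge1$, by \eqref{eq:doub}. So the identity from $E$ to $(E,D)$ is quasisymmetric.

\paragraph{Dimension}
Let $\{x_i\}$ be a maximal $s$-separated subset of $E$. By \eqref{eq:comp}, for each $i$ there is a node $\nu_i$ with
\[
x_i\in B_{\nu_i},\qquad r_{\nu_i}\le s,\qquad \diam_D(E\cap B(x_i,s))\le Cw(\nu_i).
\]
A given node occurs for at most nine indices. Hence
\[
\sum_i\diam_D(E\cap B(x_i,s))^p\le C\sum_{r_\nu\le s}w(\nu)^p\longrightarrow0\qquad(s\to0),
\]
and $(E,D)$ has Hausdorff dimension at most $p$. \qed

\section{Proof of Theorem \ref{thm:one}}

Let $Z(B)$ be the sum of the $p$-th powers of the weights of all finite paths of children starting from $B$. We include the trivial path, and we do not require the balls to meet $E$. In Part \ref{part:balls} we prove the following.

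\begin{theorem}[Summability]\label{thm:sum}
Assume {\rm(R)}, and fix $p$ and $J$. There is $k$ such that the following holds for all sufficiently small $\tau$. Almost surely one can assign rules to the inner balls, using $k$-cuts of $\eta$, so that $Z(B)\le2W(B)$ for every inner $B$. Here the $W(B)$ are random variables with $\EE W(B)\le2$.
\end{theorem}

Take $B_0=B(0,2^n)$ and $E=\eta\cap\overline B(0,2^{n-1})$. Give the inner balls the rules of Theorem \ref{thm:sum}, and all other balls the plain rule.

Call a ball a \emph{boundary ball} if it meets $\overline\HH$ and is not inner. Its centre is within $24$ radii of the real line. So under the plain rule at most $CJ$ heavy children are boundary balls, with $C$ absolute. Since $p>1$, we can choose $J$, and later $\tau$, such that
\begin{equation}\label{eq:bdry}
CJ^{1-p}\le\tfrac14,\qquad N_L\tau^p\le\tfrac14.
\end{equation}
Then the paths from $B_0$ made of boundary balls have $\sum w^p\le2$. Extend these paths by one step to an inner ball. The result is a deterministic collection of paths $\nu$ with $\sum w(\nu)^p<\infty$. Over this collection, $\sum w(\nu)^p\,2W(B_\nu)$ has finite mean. Every node either consists of boundary balls or extends a path of the collection. So the sum of $w^p$ over all nodes is almost surely finite.

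Proposition \ref{prop:tree} gives $\Cdim E\le p$. Let $n\to\infty$, and let $p\downarrow1$ along a sequence. This gives $\Cdim\eta[0,t]\le1$ for all $t$. The reverse inequality holds because a nondegenerate continuum has Hausdorff dimension at least $1$. \qed

\part{Deviation estimates for the good balls}\label{part:balls}

\section{The local cut event}

\begin{proposition}\label{prop:local}
Assume {\rm(R)}. For every $\delta>0$ there is $k$ such that each inner ball $B$ has an event $L(B)\in\F(8B)$ with $\PP[L(B)^c]\le\delta/3$, on which $\eta$ almost surely has a $k$-cut at $B$ of cost less than $\varepsilon_0$.
\end{proposition}

\begin{proof}
Let $r$ be the radius of $B$. By a cut we mean a $k$-cut at $B$ for some $k$.

\paragraph{Cheap cuts of the trace}
By (R), the circle $\partial(\frac72B)$ is covered by finitely many open sets that meet it, have diameter less than $r/2$, and have boundaries meeting $\eta$ in finite sets. Let $O$ be the union of $\frac72B$ and these sets. Then $3B\subset O\subset4B$, and $\eta\cap\partial O$ is a finite subset of $A_B$.

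Put each point of this subset in the interior of a cut disc of order $j$. Remove these interiors from $\eta\cap A_B$. The remaining parts inside and outside $O$ are disjoint compact sets, so the discs form a cut. Since $j$ is arbitrary, $\eta$ has cuts of arbitrarily small cost.

\paragraph{A finite list of candidates}
Consider the segments of $S$ in $7B$ that meet $\overline{6B}$. There are finitely many, and by (S2) their unordered collection is $\F(8B)$-measurable. It determines the maximal number $N<\infty$ of non-overlapping time intervals during which $S$ crosses $\overline{6B}\setminus5B$.

Fix $l\ge j_0$. By a deterministic rule that commutes with translations and dilations, split each of these segments into finitely many consecutive \emph{pieces} of diameter at most $2^{-l-3}r$.

An ordering $\pi$ of the segments also orders the pieces. A \emph{$\pi$-past} is the union of an initial part of one segment and all segments preceding it. Let $H_\pi$ be the union, over all $\pi$-pasts $K$, of those components of $6B\setminus K$ whose closures lie in $6B$. For a set $P$ of pieces, put
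\[
F(\pi,P)=\{x\in\overline{5B}\setminus H_\pi:\ \text{the first piece containing $x$ is not in }P\}.
\]
These sets form a finite, $\F(8B)$-measurable list $\mathcal L_l$.

\paragraph{One candidate is nearly the trace}
Call a bubble \emph{large} if it meets $\overline{5B}$ and its closure is not contained in $6B$. By (S1) there are at most $N$ large bubbles. Let $\pi$ be the true order of the segments. Let $P$ consist of the pieces whose time intervals lie in $[a_V,b_V]$ for some large $V$. We claim that $F=F(\pi,P)$ satisfies
\begin{equation}\label{eq:cand}
\eta\cap\overline{5B}\ \subset\ F\ \subset\ \eta\cup(\text{at most $2N$ pieces}).
\end{equation}

Let $x\in\eta\cap\overline{5B}$. The components forming $H_\pi$ are bounded components of sets $\HH\setminus S[0,t]$, so $x\notin H_\pi$ by (S1). Suppose that $x$ lies in a piece of $P$ belonging to $V$. Then $x\in\partial V\cap\HH\subset S[0,a_V]$, so $x$ also lies in an earlier piece. Hence $x\in F$.

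Now let $x\in F\setminus\eta$, and let $V$ be its bubble. If $\overline V\subset6B$, then $V\subset H_\pi$ by (S1), which is impossible. So $V$ is large. The first visit of $S$ to $x$ occurs in $(a_V,b_V]$. The first piece containing $x$ is not in $P$, so its time interval has $a_V$ or $b_V$ in its interior. There are at most $2N$ such pieces, and \eqref{eq:cand} follows.

Cover each exceptional piece that meets $A_B$ by a cut disc of order $l$, and add a sufficiently cheap cut of $\eta$. If $2Nl^{1-p}<\varepsilon_0$, this gives a cut of $F$ of cost less than $\varepsilon_0$.

\paragraph{Conclusion}
Let $L(B)$ be the event that
\begin{itemize}
\item $2Nl^{1-p}<\varepsilon_0$, and
\item each member of $\mathcal L_l$ that has a cut of cost less than $\varepsilon_0$ has a $k$-cut of cost less than $\varepsilon_0$.
\end{itemize}
This event is in $\F(8B)$. On it the set $F$, and hence $\eta$, has the required $k$-cut. For one fixed ball, $\PP[L(B)^c]$ is as small as we wish if we take first $l$ and then $k$ large, because $N$ and $\mathcal L_l$ are finite. The construction commutes with translations and dilations. So Lemma \ref{lem:contig} gives the bound for all inner balls.
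\end{proof}

\section{Proof of Theorem \ref{thm:sum}}\label{sec:rec}

\paragraph{Good balls}
We define \emph{$d$-good} inner balls by induction on $d$. All inner balls are $0$-good. Given the $d$-good balls, let $W_d(B)$ be the sum of the $p$-th powers of the weights of all paths $B=B^0,\dots,B^n$, $n\ge0$, such that
\begin{itemize}
\item each $B^{i+1}$ is a heavy or light child of $B^i$ under the plain rule, and
\item none of $B^0,\dots,B^{n-1}$ is $d$-good.
\end{itemize}
Thus $W_d(B)=1$ if $B$ is $d$-good. We call $B$ $(d+1)$-good if:
\begin{enumerate}
\item[(a)] $L(B)$ occurs;
\item[(b)] for every cut disc at $B$, of any order $j\in[j_0,k]$, at least $\lceil j/2\rceil$ of its rings consist of $d$-good balls;
\item[(c)] $\tau^p\sum W_d(B')\le1/4$, where the sum is over the light children of $B$ under the cut rule.
\end{enumerate}
The children in (c) do not depend on the choice of cut. By \eqref{eq:nest} and induction, $d$-goodness of $B$ is in $\F(8B)$, and $W_d(B)$ is $\F(24B)$-measurable. Also by induction, the family of $d$-good balls decreases with $d$, and $W_d$ increases.

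Let $N_H=N_H(J)$ be the number of heavy children under the plain rule. We take $\delta$, and later $\tau$, so small that
\begin{equation}\label{eq:tau}
N_HC_0\delta^{1/\lambda}\le\tfrac14,\qquad N_L\tau^p\le\delta/24.
\end{equation}
One more condition on $\delta$ appears below. We prove by induction that
\begin{equation}\label{eq:ind}
\PP[B\text{ is not $d$-good}]\le\delta\qquad\text{for all inner }B.
\end{equation}
This is trivial for $d=0$. Assume it for $d$.

\paragraph{Deviation for (c)}
In a path counted by $W_d(B)$, consider the balls $B^i$ from which a heavy step is taken. By \eqref{eq:nest} and \eqref{eq:away}, the corresponding balls $16B^i$ are disjoint. We apply \eqref{eq:dec} to them and bound the heavy weights by $1$. This gives
\begin{equation}\label{eq:EW}
\EE W_d(B)\le\sum_{n\ge0}\big(N_HC_0\delta^{1/\lambda}+N_L\tau^p\big)^n\le2.
\end{equation}
By Markov's inequality, (c) fails with probability at most $8N_L\tau^p\le\delta/3$.

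\paragraph{Deviation for (b)}
There are at most $C4^j$ cut discs of order $j$. If (b) fails for one of them, more than $j/2$ of its rings contain a ball that is not $d$-good. Different rings have disjoint collars, so \eqref{eq:dec} applies to one ball from each. For small $\delta$, the probability that (b) fails is therefore at most
\[
\sum_{j\ge j_0}C4^j2^j\big(3840\,C_0\delta^{1/\lambda}\big)^{j/2}\le C'\delta^{j_0/(2\lambda)}\le C'\delta^2.
\]
The constant $C'$ is absolute; in particular it does not depend on $k$. We require $C'\delta\le1/3$. Together with Proposition \ref{prop:local}, this proves \eqref{eq:ind} for $d+1$.

\paragraph{Conclusion}
Call $B$ \emph{good} if it is $d$-good for every $d$, and let $W=\sup_dW_d$. Then $\EE W(B)\le2$ by \eqref{eq:EW}. By monotone convergence, $W(B)=1$ for good $B$, while for other $B$
\[
W(B)=1+\sum t(B,B')^pW(B'),
\]
summed over the children under the plain rule. Condition (b) involves finitely many balls. So a good ball satisfies (b) with good balls, and (c) with $W$.

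Give each good ball the cut rule, with a $k$-cut of cost less than $\varepsilon_0$ and with rings made of good balls. Its heavy children then satisfy
\[
\sum t(B,B')^p\le3840\sum\lceil j/2\rceil^{1-p}\le7680\,\varepsilon_0<\tfrac14.
\]
Give the other inner balls the plain rule.

Let $Z_n$ be the part of $Z$ coming from paths with at most $n$ steps. We have $Z_0=1\le2W$. Suppose that $Z_n\le2W$ for all inner balls. For good $B$,
\[
Z_{n+1}(B)\le1+2\cdot\tfrac14+2\cdot\tfrac14=2W(B).
\]
For other $B$, the recursion for $W$ gives $Z_{n+1}(B)\le2W(B)$. Hence $Z\le2W$. \qed

\part{Lower bound for $\kappa$ near $8$}\label{part:lower}

\section{Random continua}

The next lemma is a version of Pansu's criterion \cite{Pan}; see also \cite[Chapter 4]{MT}.

\begin{lemma}\label{lem:pansu}
Let $E\subset\C$ be compact and $s\in(0,1]$. Suppose that there are $c,C>0$ and a probability measure $\mathbf Q$ on continua $\Gamma\subset E$ with $\diam\Gamma\ge c$, such that
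\begin{equation}\label{eq:frost}
\mathbf Q[\Gamma\cap B(x,r)\ne\emptyset]\le Cr^s\qquad\text{for all }x,r.
\end{equation}
Then $\Cdim E\ge2/(2-s)$.
\end{lemma}

\begin{proof}
Let $q=2/(2-s)$, and suppose that a quasisymmetric image $f(E)$ has zero Hausdorff $q$-measure. By compactness and the $5r$-covering lemma, there are finitely many disjoint balls $B_i=B(f(x_i),\rho_i)$ of $f(E)$ such that the $5B_i$ cover $f(E)$ and $\sum\rho_i^q$ is arbitrarily small.

Let $r_i=\dist(x_i,E\setminus f^{-1}(B_i))$. The discs $B(x_i,r_i/2)$ are disjoint, so $\sum r_i^2$ is bounded in terms of $\diam E$. By quasisymmetry, $f^{-1}(5B_i)\subset B(x_i,Hr_i)$ for a constant $H=H(f)$.

Each $f(\Gamma)$ is connected, with diameter at least some fixed $c'>0$. So $c'\le10\sum\rho_i$, summed over those $i$ for which $\Gamma$ meets $B(x_i,Hr_i)$. Averaging and applying H\"older's inequality, we get
\[
c'\le C'\sum_i\rho_ir_i^s\le C'\Big(\sum_i\rho_i^q\Big)^{1/q}\Big(\sum_ir_i^2\Big)^{s/2}.
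\]
This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:two}}

Let $Q_0$ be the closed unit square centred at $100i$. The \emph{squares of level $n$} are the closed squares of side $M^{-n}$ in the grid that subdivides $Q_0$. Let $Q$ have level $n$. A \emph{row} of $Q$ is a horizontal line of $3M$ squares of level $n+1$ that spans $3Q$ and passes through the interior of $Q$. \emph{Columns} are defined in the same way. Thus $Q$ has $M$ rows and $M$ columns. In Part \ref{part:squares} we prove the following.

\begin{theorem}[Good squares]\label{thm:squares}
Fix an integer $M\ge80\lceil2\lambda\rceil$. If $\kappa$ is close enough to $8$, then with probability at least $1/2$ there is a family of \emph{good} squares, containing $Q_0$, such that:
\begin{enumerate}
\item[(i)] each good square has at least $M/2$ rows and at least $M/2$ columns made of good squares;
\item[(ii)] if $Q$ is good and has side $r$, no bubble with diameter in $(r/M,r]$ meets $5Q$;
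\item[(iii)] no bubble of diameter greater than $1$ meets $5Q_0$.
\end{enumerate}
\end{theorem}

Choose $M$ so large that $s=1-\log12/\log M$ satisfies $2/(2-s)\ge q$. Fix a configuration as in the theorem.

\paragraph{Random crosses}
Let $\Gamma_0=\{Q_0\}$. Given $\Gamma_n$, choose for each of its squares a row and a column uniformly among those made of good squares. Let $\Gamma_{n+1}$ be the set of all squares in the chosen rows and columns.

If $Q,Q'\in\Gamma_n$ intersect, then each row of $Q$ meets each column of $Q'$. So by induction the union of $\Gamma_n$ is connected. Each $Q\in\Gamma_n$ contains a square of $\Gamma_{n+1}$, and each square of $\Gamma_{n+1}$ lies in $3Q$ for some $Q\in\Gamma_n$. Hence the unions converge in the Hausdorff metric to a continuum $\Gamma$, and
\[
\diam\Gamma\ge1,\qquad\Gamma\subset\bigcup_{Q\in\Gamma_n}5Q\quad\text{for every }n.
\]
By (ii) and (iii), $\Gamma$ meets no bubble. Thus $\Gamma\subset\eta\cap5Q_0$.

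A given square of level $n+1$ lies in a row of three squares of level $n$, and in a column of three. Each row or column is chosen with conditional probability at most $2/M$. So a given square of level $n$ belongs to $\Gamma_n$ with probability at most $(12/M)^n=M^{-ns}$. This gives \eqref{eq:frost}.

\paragraph{Zero--one law}
Let $\mathcal A$ be the class of compact sets that satisfy the hypothesis of Lemma \ref{lem:pansu} with this $s$. For fixed $c$ and $C$ the hypothesis is closed in the Hausdorff metric. Indeed, the measures $\mathbf Q$ have weak subsequential limits, and meeting an open ball is an open condition. So $\mathcal A$ is Borel. It is also preserved by dilations and by passing to larger compact sets.

By transience of $\eta$, the event $\{\eta[0,t]\in\mathcal A\}$ has positive probability for some $t$. By scaling, its probability does not depend on $t$. These events decrease as $t\downarrow0$. Blumenthal's law for the driving Brownian motion shows that their intersection has probability one. Lemma \ref{lem:pansu} completes the proof. \qed

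\part{Deviation estimates for the good squares}\label{part:squares}

In this part $\kappa\in[7,8)$.

\section{Large bubbles}

The behaviour of local events as $\kappa\uparrow8$ is also studied in \cite[Section 4]{LZ}. We derive the form we need from the Cardy-type martingale for two boundary points (see \cite{RS}), evaluated at interior points.

\begin{lemma}\label{lem:twopoint}
For fixed distinct $z,z'\in\HH$, the probability that $z$ and $z'$ lie in the same bubble tends to $0$ as $\kappa\uparrow8$.
\end{lemma}

\begin{proof}
Let $g_t$ be the Loewner maps, driven by $\sqrt\kappa\,\mathsf B_t$. Put $X_t=g_t(z)-\sqrt\kappa\,\mathsf B_t$ and $Y_t=g_t(z')-\sqrt\kappa\,\mathsf B_t$. Let $T$ be the first time that one of the points is swallowed. For $t<T$, the ratio $\zeta_t=X_t/Y_t$ lies in $\C\setminus(-\infty,0]$ and differs from $1$. By It\^o's formula,
\[
d\zeta=\Big(\frac{2(1-\zeta^2)}{\zeta}-\kappa(1-\zeta)\Big)\frac{dt}{Y^2}-\sqrt\kappa\,\frac{1-\zeta}{Y}\,d\mathsf B.
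\]
Let $\theta=8/\kappa-1$ and
\[
G(\zeta)=(1-\zeta)^\theta\int_0^1\big(1-v(1-\zeta)\big)^{-4/\kappa}\,\theta v^{\theta-1}\,dv.
\]
Then $G'(\zeta)=-\theta\zeta^{-4/\kappa}(1-\zeta)^{\theta-1}$. It follows that $G(\zeta_t)$ is a local martingale, when the branch of $(1-\zeta)^\theta$ is followed continuously. The modulus $|G|$ does not depend on this branch.

On the disc $|1-\zeta|\le1/2$ we have $|G|\le1+C\theta$. Any other point of the slit plane can be joined to this disc by a path on which $\int|G'|\le C\theta$, since $4/\kappa\le4/7$ and $|G'|=O(\theta|\zeta|^{-10/7})$ at infinity. Hence $|G|\le1+C\theta$ everywhere.

Suppose that $z,z'$ lie in one bubble $V$. The hyperbolic distance between $X_t$ and $Y_t$ in $\HH$ is then at most that between $z$ and $z'$ in $V$. So $|X_t-Y_t|=O(\operatorname{Im}X_t)$. Also $\operatorname{Im}X_t/|X_t|\to0$ as $t\uparrow T$, almost surely \cite{Sch}. Thus $\zeta_t\to1$ and $G(\zeta_t)\to0$. Optional stopping gives
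\[
|G(z/z')|\le(1+C\theta)\big(1-\PP[z,z'\text{ lie in one bubble}]\big).
\]
The left side tends to $1$ as $\theta\to0$.
\end{proof}

\begin{proposition}\label{prop:large}
For each compact $K\subset\HH$ and each $a>0$, the probability that a bubble of diameter at least $a$ meets $K$ tends to $0$ as $\kappa\uparrow8$.
\end{proposition}

\begin{proof}
By a finite covering, we may replace $K$ by a ball $B=B(z_0,r)$ with $10B\subset\HH$. We may also assume $a\le r$. For $b>0$, let $A_b$ be the event that there is a time interval of length at most $b$ whose image under $S$ lies in $2B$ and has diameter at least $a/2$. By (S2), $A_b\in\F(5B)$.

\paragraph{Thin segments}
We first estimate the same event for the whole-plane curve $S^\circ$. Suppose it occurs for an interval starting at $t$. Let $t_z$ be the hitting time of $z$. The set $S^\circ[t-b,t]$ has area $b$, and almost every $z$ in it satisfies
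\[
\diam S^\circ[t_z,t_z+2b]\ge\max(a/2,\ |z-z_0|-2r).
\]
For fixed $z$, the left side has the law of $\Delta=\sqrt{2b}\,\diam S^\circ[0,1]$. Integrating over $z$ and using (S4), we get
\[
b\,\PP^\circ[A_b]\le\pi\,\EE\big[(\Delta+2r)^2;\ \Delta\ge a/2\big]\le C(a,r)\,\EE\Delta^3\le C'(a,r)\,b^{3/2}.
\]
By Lemma \ref{lem:contig}, $\PP[A_b]\to0$ as $b\to0$, uniformly in $\kappa\in[7,8)$.

\paragraph{Conclusion}
Suppose that a bubble $V$ of diameter at least $a$ meets $B$. Then some subinterval of $[a_V,b_V]$ has its image in $2B$, with diameter at least $a/2$. Since $\eta$ has zero area, outside $A_b$ we get $\area(V\cap2B)\ge b$. So the probability in question is at most
\[
\PP[A_b]+b^{-2}\int_{2B}\int_{2B}\PP[z,z'\text{ lie in one bubble}]\,dz\,dz'.
\]
Let $\kappa\uparrow8$, using Lemma \ref{lem:twopoint} and dominated convergence. Then let $b\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm:squares}}

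We consider only the squares obtained from $Q_0$ by repeatedly passing to rows and columns. They lie in $5Q_0$. For such a square $Q$ of side $r$, let $B_Q$ be the concentric ball of radius $2r$.

\paragraph{The local event}
Let $P(Q)$ be the event that some rational point of $3B_Q$ has a pocket of diameter at least $r/M$ which its flow lines enclose before leaving $4B_Q$. Pockets are defined in (S3), which also gives $P(Q)\in\F(5B_Q)$.

Each pocket lies in a bubble, by (S1). So $\PP[P(Q_0)]\to0$ as $\kappa\uparrow8$, by Proposition \ref{prop:large}. By Lemma \ref{lem:contig}, $\sup_Q\PP[P(Q)]\to0$ as well.

Suppose that a bubble $V$ with diameter in $(r/M,r]$ meets $5Q$. Then $\overline V\subset3B_Q$, and $V$ contains a compact arc of diameter at least $r/M$. Take a rational $z\in V$ that is hit so soon after $a_V$ that $S[0,t_z]$ misses the arc. The arc lies in a pocket of $z$ contained in $V$. By (S3), $P(Q)$ occurs. Thus the conclusion of (ii) holds for $Q$ outside $P(Q)$.

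\paragraph{The recursion}
All squares are $0$-good. Call $Q$ $(d+1)$-good if $P(Q)$ fails and at least $M/2$ rows and $M/2$ columns of $Q$ consist of $d$-good squares. By induction these events decrease in $d$ and belong to $\F(5B_Q)$.

Put $n=\lceil2\lambda\rceil$. Suppose that every square is $d$-good with probability at least $1-\delta$. If more than $M/2$ rows of $Q$ contain a square that is not $d$-good, we can choose $n$ such squares $Q'$ in rows whose indices differ by at least $40$. The balls $10B_{Q'}$ are then disjoint. The same holds for columns. By \eqref{eq:dec},
\[
\PP[Q\text{ is not $(d+1)$-good}]\le\PP[P(Q)]+2\big(3M^2C_0\delta^{1/\lambda}\big)^n\le\PP[P(Q)]+C(M)\delta^2.
\]
Choose $\delta\le1/4$ with $C(M)\delta\le1/2$. Then choose $\kappa$ so close to $8$ that $\sup_Q\PP[P(Q)]\le\delta/2$. The bound $\delta$ now holds for all $d$.

Call $Q$ good if it is $d$-good for every $d$. Good squares satisfy (i) and (ii), and $Q_0$ is good with probability at least $3/4$. For $\kappa$ close to $8$, Proposition \ref{prop:large} gives (iii) with probability at least $3/4$. \qed

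\part{Open problems and Appendices}\label{part:app}

\section{Further research directions}
\begin{enumerate}
\item \textbf{The transition.} Is the conformal dimension monotone in $\kappa$? Does it exceed $1$ for every $\kappa\in(4,8)$ outside the closure of $\K$? This should be compared with the conjecture in \cite{LZ} of a single topological transition.
\item \textbf{The rate at $8$.} Our argument gives no rate in Theorem \ref{thm:two}. What is the order of $2-\Cdim\eta[0,1]$?
\item \textbf{Maps of the plane.} The metric in Theorem \ref{thm:one} is abstract. Can dimensions close to $1$ be reached by quasiconformal maps of $\C$?
\end{enumerate}

\appendix

\section{SLE properties}\label{app:sle}

Let $\kappa\in(4,8)$. The curve $\eta$ is continuous and transient, has zero area, and has bounded bubbles \cite{RS}. Statements (S1)--(S3) below hold almost surely. They are standard consequences of the construction of space-filling SLE by flow lines in \cite[Sections 1.2.3 and 4.3]{MS}.

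\begin{enumerate}
\item[(S1)] \emph{Filling of bubbles.} The curve $S:[0,\infty)\to\overline\HH$ is continuous, transient and onto. The hitting times $t_z$ of rational points are dense. Each bubble $V$ is a component of $\HH\setminus S[0,a_V]$, and $S[a_V,b_V]=\overline V$. These intervals have disjoint interiors. For every $t$, the bounded components of $\HH\setminus S[0,t]$ are disjoint from $\eta$.

\item[(S2)] \emph{Locality.} The \emph{segments of $S$ in a ball $U$} are the restrictions of $S$ to the closures of the components of $S^{-1}(U)$, up to time shift. If $U'$ is a ball with $\overline U\subset U'\subset\HH$, their unordered collection is a function of $h|_{U'}$ modulo $2\pi\chi$. This is \cite[Lemma 2.4]{GMS} for the whole-plane curve. The function is defined by flow lines stopped on leaving $U'$. So it is the same for the chordal and whole-plane curves, and it commutes with translations and dilations.

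\item[(S3)] \emph{Pockets.} For rational $z\in\HH$, the boundary of $S[0,t_z]$ in $\HH$ is formed by the two flow lines from $z$ with angles $\pm\pi/2$. A \emph{pocket} of $z$ is a component of $\HH\setminus S[0,t_z]$ that is relatively compact in $\HH$. The pockets are the regions that the two flow lines enclose on their unfilled side. They are enclosed in the order in which $S$ fills them. In particular, if $z$ lies in a bubble $V$, the pockets in $V$ are enclosed before the flow lines leave $\overline V$. The flow lines stopped on leaving a ball $U$, and the pockets that they enclose, are $\F(U)$-measurable.

\item[(S4)] \emph{A bound uniform in $\kappa$.} Let $S^\circ$ be whole-plane space-filling $\mathrm{SLE}_\kappa$, parametrized by area, with $S^\circ(0)=0$. For fixed $z$ and $c>0$, both $S^\circ(t_z+\cdot)-z$ and $c^{-1/2}S^\circ(c\,\cdot)$ have the law of $S^\circ$. Run $S^\circ$ from time $0$ until it leaves the unit disc. The probability that it fills no disc of radius $\varepsilon$ decays faster than any power of $\varepsilon$ \cite[Section 3]{GHM}. This estimate is uniform for $\kappa\in[7,8)$ by the work of Ambrosio and Miller \cite{AM} on tightness as $\kappa\uparrow8$. We use only the consequence, obtained by scaling, that
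\[
\sup_{\kappa\in[7,8)}\EE\big[(\diam S^\circ[0,1])^3\big]<\infty.
\]
\end{enumerate}

Finally, we use the following result of Kavvadias, Miller and Schoug. It is the qualitative part of the removability criterion recalled in \cite[Section 2.8]{KMS} and verified in \cite[Section 5]{KMS}.

\begin{theorem}[\cite{KMS}]
Let $\kappa\in\K$. Almost surely every point of $\eta\cap\HH$ is surrounded by arbitrarily small closed curves that meet $\eta$ in finitely many points. In particular {\rm(R)} holds.
\end{theorem}

\section{Gaussian fields}

\subsection{Decoupling}
Approximate independence across concentric annuli is a standard tool \cite{MQ}. We need a version for arbitrary disjoint balls. It follows from the Gaussian H\"older inequality of Chen, Dafnis and Paouris \cite[Theorem 1]{CDP}. That inequality concerns centred, jointly Gaussian vectors $X_1,\dots,X_n$ whose joint covariance matrix is at most $\lambda$ times its block diagonal part. It states that for nonnegative measurable $g_i$,
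\begin{equation}\label{eq:cdp}
\EE\prod_ig_i(X_i)\le\prod_i\big(\EE g_i(X_i)^\lambda\big)^{1/\lambda}.
\end{equation}
For bounded $g_i$ it extends to countable Gaussian families by martingale convergence.

\begin{lemma}\label{lem:dec}
There are absolute constants $C_0,\lambda\ge1$ for which \eqref{eq:dec} holds.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the Dirichlet space of $\HH$ with zero boundary values, with norm $\|f\|^2=\frac1{2\pi}\int|\nabla f|^2$. Let $h_0=h-\EE h$.

\paragraph{The additive constants}
Let $e_i\ge0$ be the unit vector of $\mathcal H$ that is constant on $U_i$, zero outside $2U_i$, and harmonic in between. Its value on $U_i$ is $\sqrt{\log2}$. The $e_i$ are orthogonal. So $h=h'+\sum\xi_ie_i$, where the $\xi_i$ are independent standard Gaussians, independent of $h'$. Given $h'$, the events $A_i$ are independent.

The law of $\sqrt{\log2}\,\xi_i$ modulo $2\pi\chi$ has a density with respect to the uniform law. Since $\chi<1$, this density lies in $[1/C_1,C_1]$ for an absolute constant $C_1$. Let $g_i\in[0,1]$ be the average of $\one_{A_i}(h+c)$ over $c\in[0,2\pi\chi)$. Then
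\[
C_1^{-1}g_i\le\PP[A_i\mid h']\le C_1g_i.
\]

\paragraph{The field modulo constants}
The variable $g_i$ depends only on $h|_{U_i}$ modulo all constants. Equivalently, it is a function of the variables $(h_0,v)$ with $v\in\mathcal H_i$, where $\mathcal H_i$ is the orthogonal complement of the functions constant on $U_i$. Let $P_i$ be the projection onto $\mathcal H_i$.

Let $f\in\mathcal H$. By the Poincar\'e inequality and extension, $f|_{U_i}$ minus its mean extends to a function $f_i$ supported in $2U_i$, with
\[
\|f_i\|^2\le\frac\lambda{2\pi}\int_{U_i}|\nabla f|^2.
\]
By scaling, $\lambda$ is absolute. Since $P_if=P_if_i$, we get $\sum\|P_if\|^2\le\lambda\|f\|^2$. By duality, $\|\sum v_i\|^2\le\lambda\sum\|v_i\|^2$ for $v_i\in\mathcal H_i$. This is the hypothesis of \eqref{eq:cdp}. Therefore
\[
\PP\Big[\bigcap_iA_i\Big]\le\EE\prod_iC_1g_i\le\prod_iC_1(\EE g_i)^{1/\lambda}\le\prod_iC_1^2\,\PP[A_i]^{1/\lambda}.\qedhere
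\]
\end{proof}

\subsection{Comparison between balls}
Let $\mathcal P_\kappa$ be the following collection of laws of fields on the unit disc $\mathbb D$, modulo $2\pi\chi$. It contains the law of the whole-plane field. It also contains the law of $h|_U$, translated and dilated to $\mathbb D$, for each ball $U$ with $2U\subset\HH$.

\begin{lemma}\label{lem:contig}
For each $\varepsilon>0$ there is $\varepsilon'>0$, independent of $\kappa\in(4,8)$, with the following property. An event of probability at most $\varepsilon'$ under one law of $\mathcal P_\kappa$ has probability at most $\varepsilon$ under all of them.
\end{lemma}

\begin{proof}
By the Markov property, each of these fields is the restriction of $\phi+g$, where $\phi$ is a zero-boundary field on $2\mathbb D$ and $g$ is an independent harmonic function. We may take $g(0)\in[0,2\pi\chi)$. The Gaussian function $g-g(0)$ has uniformly bounded mean, and its covariance is at most the one in the whole-plane case. So $\sup_{\frac32\mathbb D}|g|$ is tight, uniformly over the laws and over $\kappa$.

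If this supremum is at most $R$, then $g|_{\mathbb D}$ extends to a compactly supported function on $2\mathbb D$ of Dirichlet norm at most $CR$. The Cameron--Martin formula and the Cauchy--Schwarz inequality then give, for each event $A$,
\[
\PP[\phi+g\in A\mid g]\le C(R)\,\PP[\phi\in A]^{1/2},\qquad
\PP[\phi\in A]\le C(R)\,\PP[\phi+g\in A\mid g]^{1/2}.
\]
Apply the second inequality to the law under which $A$ is unlikely, and the first to any other law. Taking $R$ large and then $\varepsilon'$ small proves the lemma.
\end{proof}

\begin{thebibliography}{MT26b}
\bibitem[AM22]{AM} V. Ambrosio and J. Miller. A continuous proof of the existence of the $\mathrm{SLE}_8$ curve. arXiv:2203.13805.
\bibitem[Bef08]{Bef} V. Beffara. The dimension of the SLE curves. \emph{Ann. Probab.} 36 (2008).
\bibitem[BHL25]{BHL} I. Binder, H. Hakobyan and W.-B. Li. Conformal dimension of the Brownian graph. \emph{Duke Math. J.} 174 (2025). arXiv:2309.02350.
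\bibitem[CLM24]{CLM} G. Cai, W.-B. Li and T. Mesikepp. Quasisymmetric geometry of low-dimensional random spaces. arXiv:2412.06366.
\bibitem[Car13]{Car13} M. Carrasco Piaggio. On the conformal gauge of a compact metric space. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46 (2013).
\bibitem[Car14]{Car14} M. Carrasco Piaggio. Conformal dimension and canonical splittings of hyperbolic groups. \emph{Geom. Funct. Anal.} 24 (2014).
\bibitem[CCD88]{CCD} J. T. Chayes, L. Chayes and R. Durrett. Connectivity properties of Mandelbrot's percolation process. \emph{Probab. Theory Related Fields} 77 (1988).
\bibitem[CDP15]{CDP} W.-K. Chen, N. Dafnis and G. Paouris. Improved H\"older and reverse H\"older inequalities for Gaussian random vectors. \emph{Adv. Math.} 280 (2015).
\bibitem[GHM20]{GHM} E. Gwynne, N. Holden and J. Miller. An almost sure KPZ relation for SLE and Brownian motion. \emph{Ann. Probab.} 48 (2020).
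\bibitem[GMS19]{GMS} E. Gwynne, J. Miller and S. Sheffield. Harmonic functions on mated-CRT maps. \emph{Electron. J. Probab.} 24 (2019).
\bibitem[GP20]{GP} E. Gwynne and J. Pfeffer. Connectivity properties of the adjacency graph of $\mathrm{SLE}_\kappa$ bubbles for $\kappa\in(4,8)$. \emph{Ann. Probab.} 48 (2020).
\bibitem[KMS23]{KMS} K. Kavvadias, J. Miller and L. Schoug. Conformal removability of non-simple Schramm--Loewner evolutions. arXiv:2302.10857.
\bibitem[KL04]{KL} S. Keith and T. Laakso. Conformal Assouad dimension and modulus. \emph{Geom. Funct. Anal.} 14 (2004).
\bibitem[LZ25]{LZ} H. Liu and Z. Zhuang. Schramm--Loewner evolution contains a topological Sierpi\'nski carpet when $\kappa$ is close to 8. arXiv:2506.09609.
\bibitem[MT10]{MT} J. Mackay and J. Tyson. \emph{Conformal Dimension: Theory and Application}. Amer. Math. Soc., 2010.
\bibitem[MQ20]{MQ} J. Miller and W. Qian. The geodesics in Liouville quantum gravity are not Schramm--Loewner evolutions. \emph{Probab. Theory Related Fields} 177 (2020).
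\bibitem[MS17]{MS} J. Miller and S. Sheffield. Imaginary geometry IV: interior rays, whole-plane reversibility, and space-filling trees. \emph{Probab. Theory Related Fields} 169 (2017).
\bibitem[MT26a]{MTsphere} J. Miller and Y. Tian. The conformal dimension of the Brownian sphere is two. arXiv:2603.24473.
\bibitem[MT26b]{MTtree} J. Miller and Y. Tian. The conformal dimension of the Brownian tree is one. arXiv:2604.25769.
\bibitem[Pan89]{Pan} P. Pansu. Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative. \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 14 (1989).
\bibitem[RS05]{RS} S. Rohde and O. Schramm. Basic properties of SLE. \emph{Ann. of Math.} 161 (2005).
\bibitem[RS21]{RoSu} E. Rossi and V. Suomala. Fractal percolation and quasisymmetric mappings. \emph{Int. Math. Res. Not.} (2021).
\bibitem[Sch01]{Sch} O. Schramm. A percolation formula. \emph{Electron. Commun. Probab.} 6 (2001).
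\end{thebibliography}

\end{document}
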